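# Integer Multiflows in Graphs Excluding Minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *rounding gap* of a graph measures the congestion that is lost when a fractional multicommodity flow is replaced by one path per demand. Randomised rounding bounds it by $O(\log n/\log\log n)$, and a conjecture of Chekuri, Shepherd and Weibel predicts that it is bounded on every proper minor-closed class. We prove that, for fixed $H$, the rounding gap of $H$-minor-free graphs is at most a constant times that of planar graphs of the same order, and that it is $O(\log\log n)$. Thus the gap is bounded on all proper minor-closed classes if and only if it is bounded on planar graphs. We leave this last case open.

The proof relies on tree-decompositions whose adhesions are joined by paths of low congestion, which Geniet and Giocanti used to bound the basis number. We use these paths to absorb rounding errors.

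## 1 Introduction

Let $G$ be an undirected graph and $D$ a multiset of pairs of vertices, called *demands*. A *fractional routing* of $D$ sends one unit of flow between the ends of each demand. It is *integral* if each demand uses a single path. The *load* of an edge is the total flow through it.

The *rounding gap* $\rho(G)$ is the least $\rho\ge1$ with the following property: whenever some $D$ has a fractional routing with load $x$, it has an integral routing with load at most $\rho\cdot(x(e)+1)$ on every edge $e$. Up to a factor 2, this is the worst-case integrality gap of the flow relaxation of congestion minimisation in $G$, where fractional congestion below 1 is counted as 1. The classical bound is the following.

**Theorem 1.1** (Raghavan and Thompson [17]). *Every $n$-vertex graph satisfies $\rho(G)=O(\log n/\log\log n)$.*

The gap is unbounded on general graphs [2]. Chekuri, Shepherd and Weibel [7] bounded it on series-parallel and on $k$-outerplanar graphs. They conjectured that, in graphs excluding a fixed minor, the cut condition guarantees an integral routing of constant congestion. This would make $\rho$ bounded on these graphs. We know of no published improvement on Theorem 1.1 for them, even in the planar case.

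Let $\pi(n)$ be the largest rounding gap of a planar graph with at most $n$ vertices. Our main result is that excluding any minor is as good as being planar.

**Theorem 1.2.** *For every graph $H$ there is a constant $C_H$ such that every $n$-vertex $H$-minor-free graph $G$ satisfies $\rho(G)\le C_H\,\pi(n)$.*

We also show that $\pi(n)=O(\log\log n)$, which gives an unconditional bound.

**Theorem 1.3.** *For fixed $H$, every $n$-vertex $H$-minor-free graph $G$ satisfies $\rho(G)=O(\log\log n)$.*

We do not prove that $\pi$ is bounded, so the conjecture remains open. However, this is now the only question left about which *monotone* (subgraph-closed) classes have bounded rounding gap.

**Corollary 1.4.** *Let $\mathcal C$ be a monotone class.*

1. *If $\mathcal C$ has bounded treewidth, then $\rho$ is bounded on $\mathcal C$.*
2. *If $\mathcal C$ excludes no minor, then $\rho$ is unbounded on $\mathcal C$.*
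3. *Otherwise, $\rho$ is bounded on $\mathcal C$ if and only if $\pi$ is bounded.*

The Graph Minor Structure Theorem [19] builds $H$-minor-free graphs from graphs on a fixed surface by adding vortices, adding apices, and taking clique-sums. We show that handles and each of these three operations cost only a constant factor. For clique-sums, the statement is as follows.

**Theorem 1.5.** *Let $k\ge2$, and let $\mathcal G$ be a monotone class on which $\rho\le b$. If $G$ has a tree-decomposition of adhesion at most $k$ with all torsos in $\mathcal G$, then $\rho(G)\le 2^{O(k^2\log k)}\,b$.*

**Corollary 1.6.** *Graphs of treewidth $k\ge2$ have rounding gap $2^{O(k^2\log k)}$.*

### 1.1 Related problems

The closest earlier work is by Chekuri, Naves and Shepherd [6]. They handled clique-sums and surfaces for the problem of routing a constant *fraction* of the demands, and identified vortices as the remaining obstacle. Applying such a result repeatedly until all demands are routed loses a logarithmic factor. For fractional flow-cut gaps, Lee and Sidiropoulos [12] reduced the minor-free case to two conjectures, one on planar graphs and one on clique-sums.

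The integer flow-cut gap of $G$ is at most $2\rho(G)$ times its fractional flow-cut gap. Our results therefore give the Gap-Conjecture of [7] up to a factor $O(\log\log n)$ in minor-free graphs, and up to a constant in bounded treewidth. Recent preprints [15] bound the fractional flow-cut gap for planar graphs and for bounded treewidth. Our proofs do not use them.

The results extend to unsplittable demands of sizes in $(0,1]$. Round each size up to a power of 2 and treat each size separately. If the demands of rounded size $2^{-j}$ had load $x_j$, they now have load at most $\rho(2x_j+2^{-j})$, for a total of at most $2\rho(x+1)$. Much sharper bounds are known for outerplanar graphs [1].

### 1.2 Overview of the proof of Theorem 1.5

It is tempting to round the flow one torso at a time, starting at the root. Each step then sends a few surplus paths through each child, and these errors add up along the branches of the tree.

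Geniet and Giocanti [9] met a similar difficulty when combining cycle bases of torsos. Extending work of Bojańczyk and Pilipczuk [3], they changed the decomposition so that all adhesions are joined by one path system of bounded congestion, at the price of torsos that are only path-like. We send the surplus along this path system, so no error is passed to a child. The organisation of Sections 3 to 5 follows [9].

Flows raise a second difficulty: the ends of a demand may be far apart in the tree. Moving them one bag at a time loses a constant factor at each step. We show that a demand can be replaced at once by a chain of demands, each with both ends in one bag, at a total cost that depends only on the adhesion.

**Structure of the paper.** Section 2 gives definitions and basic lemmas. Section 3 treats decompositions that come with a path system. Section 4 treats path-decompositions, and Section 5 proves Theorem 1.5. Section 6 deals with surfaces and vortices and proves Theorem 1.2. Section 7 bounds $\pi(n)$, and Section 8 lists open questions.

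## 2 Preliminaries

### 2.1 Graphs and flows

Graphs are finite, and simple unless stated otherwise. For a vertex set $U$, we write $\overline U$ for its complement and $\delta(U)$ for the set of edges with exactly one end in $U$. For an edge set $F$, we write $F[U]$ for the edges of $F$ with both ends in $U$.

A *flow* is a finite family of paths with non-negative weights. Concatenating flows produces walks, which we shorten to paths without increasing any load. Demands with equal ends are discarded. We use the integrality theorem for single-commodity flows in the following form.

**Lemma 2.1.** *Suppose a flow with load $x$ sends one unit from each of the vertices $s_1,\dots,s_p$ (repetitions allowed) to a set $S$, and at most $a(v)$ units end at each $v\in S$. Then there are paths from $s_1,\dots,s_p$ to $S$ with load at most $\lceil x\rceil$, of which at most $\lceil a(v)\rceil$ end at $v$.*

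### 2.2 Rounding gap

*Capacities* $c$ are positive integers on the edges. The *congestion* of a routing is the largest ratio of load to capacity. A fractional routing of congestion at most $\lambda$, where $\lambda\ge1$, yields an integral one of congestion at most $2\lambda\rho(G)$. Conversely, taking $c=\lfloor x\rfloor+1$ shows that to bound $\rho(G)$ it suffices to round routings of congestion at most 1. The rounding gap of a graph is the maximum over its components.

Given a property of paths, we can *split $D$ by majority*. One group consists of the demands that send at least half of their flow along paths with the property, and the other group consists of the rest. For each demand, keep only the paths on its majority side and rescale. Each group then has a fractional routing with load at most $2x$.

The next lemma is a standard way of moving terminals; see [5, 6, 7].

**Lemma 2.2.** *Let $D$ have a fractional routing with load $x$. Mark one vertex on each path, and let $a(v)$ be the weight of the paths marked at $v$. There is a multiset $D'$ of demands such that:*

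1. *each vertex $v$ is an end of at most $\lceil 2a(v)\rceil$ demands of $D'$;*
2. *$D'$ has a fractional routing with load at most $2x+1$;*
3. *an integral routing of $D'$ with load $y$ yields one of $D$ with load at most $y+x+1$.*

*Proof.* Cut every path at its marked vertex. This sends one unit from each end of each demand to the marked vertices, with $2a(v)$ units ending at $v$. Lemma 2.1 replaces this flow by paths with load at most $x+1$. Move each end of each demand along its path to obtain $D'$. Concatenating with these paths gives (2) and (3). ∎

**Lemma 2.3.** *For every $S\subseteq V(G)$, we have $\rho(G)\le2\rho(G-S)+2|S|$.*

*Proof.* The demands that send at least half of their flow along paths avoiding $S$ can be routed with load at most $\rho(G-S)(2x+1)$. Every other demand sends at least $1/(2|S|)$ through some $v\in S$. Assign it to $v$, keep only the paths through $v$, and rescale. Lemma 2.1 joins both ends of all the demands assigned to $v$ to the vertex $v$. Summed over $v$, these paths have load at most $2|S|x+|S|$. ∎

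### 2.3 Tree-decompositions

Tree-decompositions $(T,\beta)$ are rooted, and a node counts as its own ancestor and descendant. The *adhesion* $\operatorname{adh}(t)$ of a node is the intersection of its bag with that of its parent, and is empty for the root. The *part* of $t$ is $G[\beta(t)]$. The *torso* of $t$ is obtained from the part by turning the adhesions of $t$ and of its children into cliques.

Let $\tau(v)$ be the highest node whose bag contains $v$. Let $\operatorname{comp}(t)$ be the set of vertices $v$ such that $\tau(v)$ is a descendant of $t$. Let $G_t$ consist of the edges with an end in $\operatorname{comp}(t)$. Every neighbour of $\operatorname{comp}(t)$ outside this set lies in $\operatorname{adh}(t)$. Each edge of $G_t$ either has both ends in $\beta(t)$, or belongs to $G_z$ for exactly one child $z$ of $t$.

As in [9], a family of paths *captures the adhesions* if it consists of a $uv$-path $P_{t,u,v}$ of $G$ for every node $t$ and every pair $u,v\in\operatorname{adh}(t)$. Its congestion is the largest number of its members, counted with multiplicity, that share an edge.

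## 3 Rounding along captured adhesions

This section proves the following counterpart of [9, Theorem 3.1].

**Theorem 3.1.** *Let $(T,\beta)$ be a tree-decomposition of $G$ of adhesion at most $k\ge1$, whose torsos have rounding gap at most $b$. If its adhesions are captured by a family of congestion $\gamma$, then $\rho(G)\le(k+1)^{O(k)}(\gamma+1)\,b$.*

### 3.1 Making demands local

We first show that a unit flow crossing a sequence of small separators can be made to pass through one fixed vertex of each.

**Lemma 3.2.** *Let $P$ be a random path starting at a fixed vertex $s$. Let $p_0=s,p_1,\dots,p_m$ be random vertices that occur on $P$ in this order, possibly with repetitions, each taking at most $k$ values. Then there are vertices $u_0=s,u_1,\dots,u_m$, with $u_j$ a possible value of $p_j$, and unit flows $F_j$ from $u_{j-1}$ to $u_j$, such that:*

1. *$F_j$ only uses edges that can occur on $P$ before $p_j$;*
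2. *the total load of $F_1,\dots,F_m$ on an edge $e$ is at most $2(k+1)k^{k+1}\Pr(e\in P)$.*

*Proof.* An *anchor* is a pair $(i,a)$, where $a$ is a possible value of $p_i$. We call $i$ its *time*. Put $\varepsilon=k^{-(k+1)}$. Anchors $(i,a)$ and $(j,a')$ with $i\le j$ are *linked* if $\Pr(p_i=a,\ p_j=a')\ge\varepsilon$. Conditioning the subpath $P[p_i,p_j]$ on this event then gives a unit flow between $a$ and $a'$. Its load on $e$ is at most $\varepsilon^{-1}\Pr(e\in P[p_i,p_j])$.

After step $j$, we hold anchors $(i_1,a_1),\dots,(i_{k+1},a_{k+1})$ such that:

- $i_1\le\dots\le i_{k+1}=j$ and $a_{k+1}=u_j$;
- $\Pr(p_{i_r}=a_r)\ge k^{1-r}$ for each $r$;
- consecutive anchors are linked.

Initially, all anchors are $(0,s)$.

At step $j$, choose for each $r$ a vertex $b_r$ with $\Pr(p_{i_r}=a_r,\ p_j=b_r)\ge k^{-r}$. Since $p_j$ takes at most $k$ values, there are $r<r'$ with $b_r=b_{r'}$. Let $u_j$ be this vertex.

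The flow $F_j$ follows the links backwards from $a_{k+1}$ to $a_{r'}$, and then the link from $(i_{r'},a_{r'})$ to $(j,u_j)$. It satisfies (1), and its load on $e$ is at most $2\varepsilon^{-1}\Pr(e\in P[p_{i_{r'}},p_j])$. Now replace the anchors numbered $r+1,\dots,k+1$ by $(j,u_j)$. The choice of $b_r$ preserves all three conditions.

Fix $\ell\ge1$. The subpath $P[p_{\ell-1},p_\ell]$ contributes to the bound for $F_j$ only if $i_{r'}<\ell\le j$. At such a step, the number of anchors with time less than $\ell$ decreases, because anchor $r'$ is replaced. From step $\ell$ on, this number never increases. Hence the subpath contributes at most $k+1$ times. These subpaths are edge-disjoint for distinct $\ell$, which proves (2). ∎

A routed demand is *local at $t$* if its ends lie in $\beta(t)$ and its flow lies in $G_t$.

**Lemma 3.3.** *Let $(T,\beta)$ have adhesion at most $k$. A unit flow from $s$ to $s'$ with load $x$ can be replaced by a chain of local demands leading from $s$ to $s'$, with total load at most $\varphi x$, where $\varphi=(k+1)^{O(k)}$.*

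*Proof.* Let $t$ be the lowest node such that the paths with all vertices in $\operatorname{comp}(t)$ have weight at least $1/2$. This is well defined, since the root has this property and every node with it is an ancestor of both $\tau(s)$ and $\tau(s')$.

If $\tau(s)=t$, put $u=s$. Otherwise, let $z_1=\tau(s),z_2,\dots,z_m$ be the path in $T$ from $\tau(s)$ to a child of $t$. The paths that leave $\operatorname{comp}(z_m)$ have weight more than $1/2$. Let $P$ be a random one of them, and let $p_j$ be its first vertex outside $\operatorname{comp}(z_j)$. Then $p_j\in\operatorname{adh}(z_j)$, and the part of $P$ before $p_j$ lies in $G_{z_j}$.

Apply Lemma 3.2. Both $u_{j-1}$ and $u_j$ lie in $\beta(z_j)$, so the demand $u_{j-1}u_j$ is local at $z_j$. The chain ends at a vertex $u=u_m\in\beta(t)$. In the same way, obtain a chain from $s'$ to some $u'\in\beta(t)$.

Route the demand $uu'$ as follows. Go back along the first chain to $s$. Go from $s$ to $s'$ along the rescaled paths inside $\operatorname{comp}(t)$. Then follow the second chain to $u'$. This flow lies in $G_t$, so the demand is local at $t$. Each chain is used twice, and each rescaling at most doubles loads, so $\varphi=16(k+1)k^{k+1}+2$ suffices. ∎

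### 3.2 Proof of Theorem 3.1

By Lemma 3.3, we may assume that each demand is local at a specified node, and that the total load is $x'\le\varphi x$.

**Projecting flows.** For each node $t$, define a multigraph $M_t$ on $\beta(t)$ with three kinds of edges:

- *real* edges, which are the edges of $G_t$ with both ends in $\beta(t)$;
- a *lower* edge $(z,u,v)$ for each child $z$ and each pair $u,v\in\operatorname{adh}(z)$;
- an *upper* edge $(t,u,v)$ for each pair $u,v\in\operatorname{adh}(t)$.

The underlying simple graph of $M_t$ is the torso of $t$. Each edge of $G$ is real at exactly one node.

Take a path in $G_t$ with both ends in $\beta(t)$, and cut it at its vertices in $\beta(t)$. Each piece is either a real edge, or a path in $G_z$ between two vertices $u,v\in\operatorname{adh}(z)$ for some child $z$. Call a piece of the second kind a *$z$-segment*. Replacing each such segment by the lower edge $(z,u,v)$ *projects* the path to $M_t$.

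Define flows $\mathcal F_t$ from the root down. The flow $\mathcal F_t$ consists of the flows of the demands local at $t$, together with the $t$-segments of the flow defined at the parent of $t$. Let $Y(t,u,v)$ be the weight of these $t$-segments between $u$ and $v$. The projection of $\mathcal F_t$ has load $x'(e)$ on a real edge $e$, load $Y(z,u,v)$ on a lower edge $(z,u,v)$, and load 0 on upper edges. Call this load $x_t$.

**Rounding in a torso.** We choose two families of paths in $M_t$.

First, route the demands local at $t$ integrally, using the rounding gap of the torso. Distribute these paths among parallel edges so that an edge on which these demands had load $y$ receives at most $by+b+1$ paths. This is possible because the integer parts of these bounds, summed over a class of parallel edges, are at least $b(\sum y+1)$.

Second, for each pair $u,v\in\operatorname{adh}(t)$, apply Lemma 2.1 to the projected $t$-segments between $u$ and $v$, scaled by at most $b$. This gives $\lfloor bY(t,u,v)\rfloor$ paths from $u$ to $v$, which we call *transit paths*.

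Put $\eta=b+k^2+2$. Together, the two families have load at most $bx_t+\eta-1$. In particular, a lower edge $(z,u,v)$ is used at most $\lfloor bY(z,u,v)\rfloor+\eta$ times, and an upper edge at most $\eta$ times.

**Assembling the paths.** Work from the root down. Replace as many uses of a lower edge $(z,u,v)$ as possible by distinct transit paths from $u$ to $v$ in $M_z$. Replace the remaining uses, of which there are at most $\eta$, by the capturing path $P_{z,u,v}$. Replace all uses of an upper edge $(t,u,v)$ by $P_{t,u,v}$.

The result is an integral routing in $G$. Each transit path is used at most once, and each capturing path at most $2\eta$ times. The load of an edge $e$ is therefore at most $b\varphi\,x(e)+(2\gamma+1)\eta$. ∎

## 4 Path-decompositions

A given decomposition need not have a capturing family of low congestion. For path-decompositions, [3, 9] overcome this with Simon's factorisation theorem. In our setting, an induction on the adhesion is enough.

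**Theorem 4.1.** *Let $\mathcal G$ be a monotone class on which $\rho\le b$, and let $k\ge2$. If $G$ has a path-decomposition of adhesion at most $k$ with all parts in $\mathcal G$, then $\rho(G)\le2^{O(k^2\log k)}\,b$.*

*Proof.* For $k\ge0$, let $b_k$ be the supremum of $\rho$ over graphs with such a decomposition. These graphs form a monotone class, and $b_0\le b$. It suffices to prove $b_k\le(k+1)^{O(k)}b_{k-1}$ for $k\ge1$.

Let the bags be $B_1,\dots,B_m$. Put $A_j=B_j\cap B_{j+1}$ for $0<j<m$, and $A_0=A_m=\varnothing$. Assign each edge to one bag that contains it. For an interval $I$ of indices, let $G_I$ consist of the vertices of the bags indexed by $I$ and the edges assigned to them.

Call $I$ *joining* if, for some $j\in I$, the set $A_j$ is empty or lies in one component of $G_I$. If $I$ is not joining, then every component of $G_I$ misses a vertex of $A_j$ for each $j\in I$. Restricting the bags to that component gives a path-decomposition of adhesion at most $k-1$. Hence every subgraph of $G_I$ has rounding gap at most $b_{k-1}$.

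Partition $\{1,\dots,m\}$ from left to right into joining intervals $I_1,\dots,I_p$, each as short as possible. This can be done because $A_m=\varnothing$. Let $\ell_i$ be the last index of $I_i$, so that $I_i\setminus\{\ell_i\}$ is not joining. Choose $j_i\in I_i$ witnessing that $I_i$ is joining, with $j_p=m$, and put $j_0=0$.

For each $i$, merge the bags with indices in $(j_{i-1},j_i]$. The adhesions of the new path-decomposition are the sets $A_{j_i}$. We capture $A_{j_i}$ by paths in $G_{I_i}$. The graphs $G_{I_i}$ are edge-disjoint, so the congestion is at most $k^2$.

From the $i$-th new torso, delete the vertices of
$$A_{j_{i-1}}\cup A_{j_i}\cup A_{\ell_{i-1}-1}\cup A_{\ell_{i-1}}\cup A_{\ell_i-1},$$
omitting the terms with $\ell_{i-1}$ when $i=1$. This deletes at most $5k$ vertices and all the edges that were added to form the torso. Each remaining component is a subgraph of $G_I$, where $I$ is $I_{i-1}\setminus\{\ell_{i-1}\}$, $\{\ell_{i-1}\}$, $I_i\setminus\{\ell_i\}$ or $\{\ell_i\}$. Its rounding gap is thus at most $b_{k-1}$.

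By Lemma 2.3, the torso has rounding gap at most $2b_{k-1}+10k$. Theorem 3.1 gives the required recurrence. ∎

## 5 Tree-decompositions of bounded adhesion

Let $\mathcal G^{+a}$ be the class of graphs that belong to $\mathcal G$ after deleting at most $a$ vertices. The following generalisation of [3, Lemma 5.9] is the main tool that we take from [9].

**Lemma 5.1** ([9, Lemma 6.1]). *Let $\mathcal G$ be monotone, and let $G$ be a connected graph with a tree-decomposition of adhesion at most $k$ and torsos in $\mathcal G$. Then $G$ has a tree-decomposition of adhesion at most $k$ such that:*

1. *every torso has a path-decomposition of adhesion at most $3k$ with parts in $\mathcal G^{+2k}$;*
2. *the adhesions are captured by a family of congestion $O(k^4)$.*

The bound on the new adhesions is explicit in the proof in [9], where each of them is a subset of an original adhesion.

*Proof of Theorem 1.5.* Since $\mathcal G$ is monotone, we may assume that $G$ is connected. Apply Lemma 5.1. The class $\mathcal G^{+2k}$ is monotone, and has rounding gap at most $2b+4k$ by Lemma 2.3. By Theorem 4.1, the new torsos have rounding gap at most $2^{O(k^2\log k)}b$. Now apply Theorem 3.1. ∎

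Corollary 1.6 follows by taking for $\mathcal G$ the graphs with at most $k+1$ vertices. Their rounding gap is $O(k)$ by Lemma 2.3.

## 6 Graphs excluding a minor

We simplify an embedded graph by repeatedly deleting a cheapest set of edges that lowers its topological complexity. Such a set turns out to be well-linked, which lets us route the flow that used it. In the end only disks remain between the vortices, and we replace the disks by trees.

### 6.1 Deleting a well-linked set of edges

We need the max-flow min-cut theorem for product demands.

**Theorem 6.1** (Klein, Plotkin and Rao [10]). *Let $G'$ be $K_h$-minor-free, with capacities $c$ and non-negative vertex weights $w$ that are not all zero. Suppose that $c(\delta(U))\ge\min(w(U),w(\overline U))$ for all $U$. Then one can simultaneously send $w(u)w(v)/w(V(G'))$ units between all pairs $u,v$ with congestion $O_h(1)$.*

For an edge set $F$, let $w_F(v)$ be the total capacity of the edges of $F$ at $v$. Say that $F$ is *well-linked in* a subgraph $G'$ if $G'$ contains the ends of all edges of $F$, and
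$$c(\delta_{G'}(U))\ge\tfrac14\min\big(w_F(U),w_F(\overline U)\big)\qquad\text{for all }U\subseteq V(G').$$

**Lemma 6.2.** *Let $D$ have a fractional routing of congestion at most 1 in $G$. Let $F\ne\varnothing$ be well-linked in a $K_h$-minor-free subgraph $G'$. Then $D$ has an integral routing of congestion $O_h(\rho(G-F)+\rho(G'))$.*

*Proof.* Split $D$ by majority, according to whether a path avoids $F$. The first group is routed in $G-F$ with congestion at most $4\rho(G-F)$.

In the second group, mark on each path an end of one of its edges in $F$. The weight marked at $v$ is at most $2w_F(v)$. Lemma 2.2 replaces this group by demands $D'$ with at most $4w_F(v)$ ends at each vertex $v$.

Route each demand of $D'$ through a random intermediate vertex, chosen with probability proportional to $w_F$. By Theorem 6.1, this can be done fractionally in $G'$ with congestion $O_h(1)$. Round this routing in $G'$. ∎

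**Lemma 6.3.** *Call some edge sets of a capacitated graph* reducing, *and let $F$ be a reducing set of minimum capacity. Suppose that, for every $U$, one of $\delta(U)\cup F[U]$ and $\delta(U)\cup F[\overline U]$ is reducing. Then $c(\delta(U))\ge\frac12\min(w_F(U),w_F(\overline U))$ for every $U$.*

*Proof.* By symmetry, assume that the first set is reducing. Minimality gives
$$c(\delta(U))\ge c(F)-c(F[U])=c(F[\overline U])+c(F\cap\delta(U))\ge\tfrac12w_F(\overline U).\qquad∎$$

### 6.2 Graphs embedded in surfaces

**Theorem 6.4.** *Every $n$-vertex graph of Euler genus at most $g$ satisfies $\rho(G)=O_g(\pi(n))$.*

*Proof.* We use induction on $g$, the case $g=0$ being the definition of $\pi$. Let $G$ be embedded in a closed surface $\Sigma$ of Euler genus $g\ge1$, and fix capacities $c$. The space $\mathcal H=H_1(\Sigma;\mathbb F_2)$ has dimension $g$, and its intersection form is non-degenerate. For a subgraph $K$, let $\langle K\rangle\subseteq\mathcal H$ be the subspace spanned by the cycles of $K$.

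Call $X\subseteq E(G)$ *reducing* if $\langle G-X\rangle\ne\mathcal H$. In that case, every component of $G-X$ has Euler genus less than $g$. Indeed, the Euler genus of its regular neighbourhood is the rank of the intersection form on the homology of that neighbourhood, and this rank is at most $\dim\langle G-X\rangle$.

The set $E(G)$ is reducing. Let $F$ be a reducing set of minimum capacity. If $F=\varnothing$, we are done by induction.

We check the hypothesis of Lemma 6.3. Put $A=\langle G[U]\rangle$ and $B=\langle G[\overline U]\rangle$. If $A+B\ne\mathcal H$, then $\delta(U)$ and its supersets are reducing. Otherwise $\mathcal H=A\oplus B$, because $A$ and $B$ are orthogonal and the form is non-degenerate. Since $F$ is reducing, deleting $F[U]$ shrinks $A$ or deleting $F[\overline U]$ shrinks $B$. The hypothesis follows.

Next, choose a non-zero linear functional on $\mathcal H$ that vanishes on $\langle G-F\rangle$. On the cycle space of $G$, it has the form $Z\mapsto|Z\cap F'|\bmod2$ for some $F'\subseteq F$. The set $F'$ is reducing, so $F'=F$.

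Cycles meet cuts evenly, so $F\mathbin\triangle\delta(U)$ represents the same functional and is also reducing. By minimality, $c(\delta(U)\cap F)\le c(\delta(U)\setminus F)$. Thus every cut keeps at least half of its capacity in $G-F$. Together with Lemma 6.3, this shows that $F$ is well-linked in $G-F$.

The graph $G-F$ excludes a clique minor whose size depends only on $g$. Apply Lemma 6.2 with $G'=G-F$, and then the induction hypothesis. ∎

### 6.3 Almost embeddability

Let $\Sigma$ be a closed surface of Euler genus at most $g$ from which $m$ open disks with disjoint closures have been removed. We say that $G$ is *$(g,m,k)$-almost embedded* in $\Sigma$ if it is an edge-disjoint union $G_0\cup G_1\cup\dots\cup G_m$ with the following properties.

- The graph $G_0$ is drawn in $\Sigma$. It meets the $i$-th boundary circle exactly in vertices $u^i_1,u^i_2,\dots$, in this cyclic order. We call these the *boundary vertices*.
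- The *vortices* $G_1,\dots,G_m$ are pairwise disjoint, and $V(G_i)\cap V(G_0)=\{u^i_1,u^i_2,\dots\}$.
- Each $G_i$ has a path-decomposition $B^i_1,B^i_2,\dots$ of width at most $k$ with $u^i_j\in B^i_j$.

**Theorem 6.5.** *Every $(g,m,k)$-almost embedded graph with $n$ vertices satisfies $\rho(G)=O_{g,m,k}(\pi(n))$.*

The replacement of disks by trees uses two known results.

- **Okamura and Seymour [14].** Suppose that all demands have their ends on one face of a plane graph, and that no cut separates more demands than its capacity. Then there is an integral routing of congestion at most 2.
- **Steiner point removal [4].** There is a constant $\alpha$ with the following property. For every planar graph with edge lengths and every set of terminals, there is a minor with one branch set containing each terminal, and no other branch sets, that stretches terminal distances by at most $\alpha$. Here each edge of the minor has the original distance between its ends as its length.

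**Lemma 6.6.** *Let $K$ be a connected capacitated graph drawn in a disk, meeting the rim exactly in vertices $v_1,\dots,v_p$, where $p\ge2$. There is a capacitated tree $Q$, drawn in the disk with leaves $v_1,\dots,v_p$, such that:*

1. *any flow in $K$ between these vertices can be moved to $Q$ without increasing its congestion;*
2. *demands between these vertices that have congestion at most $\lambda$ in $Q$, where $\lambda\ge1$, have an integral routing of congestion $O(\lambda)$ in $K$.*

*Proof.* Call the $p$ arcs of the rim between consecutive vertices $v_i$ the *gaps*. They lie in distinct faces of the drawing. Two gaps $a,a'$ split $v_1,\dots,v_p$ into two intervals. Let $d(a,a')$ be the minimum capacity of a cut separating these intervals. By planar duality, this is the distance between the faces containing $a$ and $a'$ in the dual of the drawing, with capacities as lengths.

Apply Steiner point removal to this dual, with these faces as terminals. View the edges of the resulting minor as chords of a polygon whose corners are the gaps. No two chords cross, since disjoint curves in a disk cannot have interleaved ends on the rim.

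If $p\ge3$, extend the chords to a triangulation of the polygon. Let $Q$ be its dual tree, with one leaf $v_i$ for each side. Give the edge of $Q$ dual to $aa'$ the capacity $d(a,a')$. If $p=2$, let $Q$ be a path with two edges, each with the capacity of a minimum $v_1v_2$-cut. In both cases, each edge of $Q$ splits the leaves into two intervals, and its capacity is that of a cut of $K$ separating them. This proves (1).

For (2), it suffices to check the cut condition on cuts of $K$ whose two sides are connected. If such a cut separates any demand, it splits the $v_i$ into two intervals, determined by some gaps $a,a'$. Its capacity is at least $d(a,a')$.

Take a path from $a$ to $a'$ along sides and chords, with total length at most $\alpha d(a,a')$. Each demand separated by the cut has $a$ and $a'$ on opposite sides of it. It therefore uses the edge of $Q$ dual to some step of this path. So there are at most $\lambda\alpha d(a,a')$ such demands. Apply the Okamura–Seymour theorem with capacities multiplied by $\lceil\lambda\alpha\rceil$. ∎

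We now define the complexity measure for the induction. For a connected subgraph $K$ of $G_0$, let $N(K)$ be a regular neighbourhood of $K$ in $\Sigma$. The boundary vertices in $K$ lie on boundary circles of $N(K)$. Call the circles that contain one of them *marked*, and let $\mu(K)$ be their number. Put
$$\kappa(K)=\text{(Euler genus of }N(K))+\max(0,\mu(K)-1).$$
For a disconnected subgraph, add up $\kappa$ over its components.

**Claim 6.7.** *Deleting an edge does not increase $\kappa$, and $\kappa(G_0)\le g+m$.*

*Proof.* Deleting an edge cuts the neighbourhood along an arc, which raises the Euler characteristic by 1. There are three cases.

- The arc joins two different circles. They merge and the genus is unchanged, so $\kappa$ does not increase.
- The arc joins a circle to itself and does not separate the surface. Then the Euler genus drops by at least 1, and $\mu$ increases by at most 1.
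- The arc separates the surface. The genera of the two pieces add up to the old genus. Their numbers of marked circles satisfy $\mu_1,\mu_2\le\mu$ and $\mu_1+\mu_2\le\mu+1$. Again $\kappa$ does not increase.

For the bound, add to $G_0$ the arcs of $\partial\Sigma$ between consecutive boundary vertices as new edges. The neighbourhood of this multigraph has total Euler genus at most $g$ and at most $m$ marked circles. Deleting the new edges does not increase $\kappa$. ∎

*Proof of Theorem 6.5.* All constants may depend on $g,m,k$. We use induction on $\kappa(G_0)$. Fix capacities and a fractional routing of congestion at most 1.

**The case $\kappa(G_0)>0$.** Call $X\subseteq E(G_0)$ *reducing* if $\kappa(G_0-X)<\kappa(G_0)$. The set $E(G_0)$ is reducing, and so is every superset of a reducing set. Let $F$ be a reducing set of minimum capacity.

Let $U\subseteq V(G_0)$, and take cuts in $G_0$. If deleting $F[U]$ lowers $\kappa(G_0[U])$, then $\delta(U)\cup F[U]$ is reducing, because $\kappa$ is additive. The same holds for $\overline U$. If neither happens, then
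$$\kappa(G_0-\delta(U))=\kappa(G_0-\delta(U)-F)<\kappa(G_0),$$
so $\delta(U)$ is already reducing. By Lemma 6.3, $F$ is well-linked in $G_0$.

Apply Lemma 6.2 with $G'=G_0$. We bound $\rho(G_0)$ by Theorem 6.4 and $\rho(G-F)$ by induction.

**The case $\kappa(G_0)=0$.** Split the demands by majority, according to whether a path lies in $G_0$. Theorem 6.4 handles the first group. By Lemma 2.2, the second group can be replaced by demands $D'$ whose ends lie in the vortices, and which have fractional congestion $O(1)$.

For each component $K$ of $G_0$, the surface $N(K)$ is a sphere with holes and has at most one marked circle. If $K$ has at least two boundary vertices, fill in the unmarked holes and let $Q_K$ be the tree given by Lemma 6.6. Let $G'$ be the union of these trees and the vortices.

A path of $G$ between two vortex vertices consists of vortex edges and of subpaths in components $K$ between boundary vertices. By Lemma 6.6(1), $D'$ therefore has fractional congestion $O(1)$ in $G'$. We show below that $G'$ has bounded treewidth. Corollary 1.6 then gives an integral routing of $D'$ in $G'$ with congestion $O(1)$. Lemma 6.6(2) moves its subpaths in each tree $Q_K$ back to $K$, which completes the routing.

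It remains to bound the treewidth. We use the method of [9, Section 7]. Each $Q_K$ can be drawn in a collar of the marked circle of $N(K)$, so all the trees can be drawn disjointly in $\Sigma$. Add the boundary vertices and the arcs of $\partial\Sigma$ between consecutive ones, and fill in the holes of $\Sigma$. We obtain a multigraph $M$ in a closed surface. We may assume that there is a boundary vertex, so that at least one of the filled holes is a face.

The boundary of any other face contains a cycle, since the complement of a forest in a surface is connected. Every cycle of $M$ uses one of the added arcs. Hence every face is a filled hole or is adjacent to one. The dual of $M$ is connected, so its diameter is at most $3m$.

A graph embedded in a surface of Euler genus $g$, with a dual of diameter $\Delta$, has treewidth $O((g+1)(\Delta+1))$. This is [9, Corollary 7.6], which is derived from [8, 13]. So $M$ has bounded treewidth.

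In a tree-decomposition of $M$, replace each $u^i_j$ by the set $B^i_j$. For any vertex of $G_i$, the vertices $u^i_j$ whose sets $B^i_j$ contain it form a subpath of a boundary cycle of $M$. The result is therefore a tree-decomposition of $G'$ of bounded width. ∎

### 6.4 Structure theorem and proof of Theorem 1.2

**Theorem 6.8** (Robertson and Seymour [19]). *For every graph $H$ there are $a,g,k$ such that every $H$-minor-free graph has a tree-decomposition of adhesion at most $k$ in which every torso becomes $(g,k,k)$-almost embeddable after deleting at most $a$ vertices.*

*Proof of Theorem 1.2.* Let $\mathcal G$ consist of all subgraphs of the torsos given by Theorem 6.8. Deleting edges preserves almost embeddability, and isolated vertices do not affect $\rho$. By Theorem 6.5 and Lemma 2.3, we have $\rho=O_H(\pi(n))$ on the monotone class $\mathcal G$. Apply Theorem 1.5. ∎

*Proof of Corollary 1.4.* Item 1 is Corollary 1.6. For the other two, let $G'$ be a minor of $G$. Consider the subgraph of $G$ formed by one spanning tree in each branch set and one edge for each edge of $G'$. Routings of $G'$ lift to this subgraph and project back, with the same loads on the edges of $G'$. So the subgraph has rounding gap at least $\rho(G')$.

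Item 2 now follows from [2]. A class of unbounded treewidth has every planar graph as a minor [18]. Together with Theorem 1.2, this gives item 3. ∎

## 7 The planar case

This section proves the following bound, which together with Theorem 1.2 gives Theorem 1.3.

**Theorem 7.1.** $\pi(n)=O(\log\log n)$.

### 7.1 Lifting maps to a torus

Equip $\mathbb R^d$ with the $\ell_1$ norm. Let $\mathbb T=\mathbb R^d/\mathbb Z^d$, where the norm of an element is the least norm of a representative. A *lift* of a map into $\mathbb T$ is a map into $\mathbb R^d$ that projects to it. A map defined on a set of vertices has *slope* at most $A$ if its values at adjacent vertices differ by at most $A$ in norm. No constant below depends on $d$.

**Theorem 7.2.** *Let $\Gamma$ be a connected planar graph with at most $N$ vertices, where $N\ge4$. Every map $\psi:V(\Gamma)\to\mathbb T$ of slope at most 1 has a lift of slope $O(\log\log N)$.*

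*Proof of Theorem 7.1 using Theorem 7.2.* Let $G$ be connected and planar, and let $D$ have a fractional routing with load $x$. Take a basic solution of the linear program whose variables are path weights, with one equation per demand and one load constraint per edge. It has at most $|D|+|E(G)|$ non-zero variables, so at most $|E(G)|$ demands use more than one path. We keep the paths of the other demands. We may thus assume that $d=|D|\le3n$ and $x\le3n$.

Replace each edge $e$ by $\lfloor x(e)\rfloor+1$ parallel edges, and spread its flow evenly over them. Let $\Gamma$ be the dual of this plane multigraph. It has $O(n^2)$ vertices. Orient the edges, and let $f(e)\in\mathbb R^d$ list the net flows of the demands on $e$. Then $\|f(e)\|\le1$. Define $f_0(e)\in\mathbb Z^d$ in the same way from an arbitrary integral routing.

For $\xi:V(\Gamma)\to\mathbb R^d$, let $\nabla\xi(e)$ be the value on the left face of $e$ minus the value on its right face. By planarity, the maps $\nabla\xi$ are exactly the circulations. Hence $f-f_0=\nabla\xi_0$ for some $\xi_0$. The projection $\psi$ of $\xi_0$ to $\mathbb T$ has slope at most 1.

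Let $\xi$ be the lift of $\psi$ given by Theorem 7.2. Then
$$f-\nabla\xi=f_0+\nabla(\xi_0-\xi)$$
is integer-valued, and has norm $O(\log\log n)$ on every edge. Its $i$-th coordinate is an integral unit flow for the $i$-th demand, so its support contains a path for that demand. Merging the parallel edges again gives load $O(\log\log n)\cdot(x(e)+1)$. ∎

### 7.2 Patching at one scale

We glue local maps over a coloured cover, in the manner of the Lipschitz extension theorem of Lang and Schlichenmaier [11]. The cover comes from the following consequence of [10], proved in [16].

**Theorem 7.3.** *There are constants $q,a$ such that, for every planar graph and every $r\ge1$, the vertices can be partitioned into clusters of diameter at most $ar$, coloured with $q$ colours, so that distinct clusters of the same colour are at distance more than $r$. Distances are measured in the whole graph.*

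Fix an integer $R\ge1$, the *scale*, and apply this theorem to $\Gamma$ with $r=2qR$. Write $N_s(X)$ for the set of vertices within distance $s$ of $X$. For a cluster $C$, put $C^+=N_{qR}(C)$. These sets are disjoint for clusters of the same colour. They have diameter at most $LR$, for an absolute integer $L$.

Let $X_i$ be the union of the clusters of colours at most $i$, with $X_0=\varnothing$. Put
$$W_i=N_{(q-i)R}(X_i),\qquad W_i'=N_{(q-i)R}(X_{i-1}).$$
Then $W_0=\varnothing$, $W_q=V(\Gamma)$ and $W_{i-1}=N_R(W_i')$. Moreover:

> $(*)$ Every vertex and every edge of $\Gamma[W_i]$ lies in $W_i'$, or in $C^+$ for some cluster $C$ of colour $i$.

Call a map into $\mathbb R^d$ *$A$-regular* if it has slope at most $A$ and all its values have norm at most $AR$. The next lemma extends a regular map without destroying integrality.

**Lemma 7.4.** *Let $A$ be a positive integer, let $U,X\subseteq V(\Gamma)$, and let $u$ be $A$-regular on $U\cap N_R(X)$. There is a $3A$-regular map $[u]$ on $U$ that equals $u$ on $U\cap X$, and that is integer-valued if $u$ is.*

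*Proof.* For $y\in\mathbb R^d$ and $s\ge0$, let $\operatorname{tr}_s(y)$ keep the first $s$ units of mass of $y$:
$$\operatorname{tr}_s(y)_i=\operatorname{sgn}(y_i)\min\Big(|y_i|,\ \max\big(0,\ s-\textstyle\sum_{j<i}|y_j|\big)\Big).$$
Changing $s$ by $\varepsilon$ changes this vector by at most $\varepsilon$ in norm. Changing $y_i$ by $\varepsilon$ changes the $i$-th coordinate by at most $\varepsilon$, and the later coordinates by at most $\varepsilon$ in total. Hence
$$\|\operatorname{tr}_s(y)-\operatorname{tr}_{s'}(y')\|\le2\|y-y'\|+|s-s'|.$$

For $v\in U\cap N_R(X)$, put $[u](v)=\operatorname{tr}_{s(v)}(u(v))$, where $s(v)=A(R-\operatorname{dist}(v,X))$. Put $[u](v)=0$ on the rest of $U$. We have $s(v)=AR$ on $X$ and $s(v)=0$ at distance $R$ from $X$, so $[u]$ has the required properties. ∎

The first application approximates $\psi$ by a map that has good lifts on all balls of radius $LR$.

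**Lemma 7.5.** *There is a map $\psi_R:V(\Gamma)\to\mathbb T$ such that, for every vertex $z$, the map $\psi_R-\psi(z)$ has an $O(1)$-regular lift on $N_{LR}(z)$.*

*Proof.* We construct a map $\chi_i$ on $W_i$ by induction on $i$. It will have the property that, for every $z$, the map $\chi_i-\psi(z)$ has an $A_i$-regular lift on $W_i\cap N_{LR}(z)$, where $A_i$ is a constant. For $i=0$ there is nothing to do. In step $i$, we apply Lemma 7.4 with $X=W_i'$.

For each cluster $C$ of colour $i$, fix a vertex $z_C\in C$ and an $A_{i-1}$-regular lift $u_C$ of $\chi_{i-1}-\psi(z_C)$ on $W_{i-1}\cap C^+$. Define
$$\chi_i=\chi_{i-1}\ \text{ on }W_i',\qquad \chi_i=\psi(z_C)+[u_C]\ \text{ on }C^+.$$
These definitions agree on overlaps. Restrict the result to $W_i$.

Now fix $z$, and put $B=N_{LR}(z)$. Let $u$ be an $A_{i-1}$-regular lift of $\chi_{i-1}-\psi(z)$ on $W_{i-1}\cap B$. Consider a cluster $C$ of colour $i$ such that $C^+$ meets $B$. Since $\psi$ has slope at most 1, the element $\psi(z_C)-\psi(z)$ has a representative $y_C$ of norm at most $2LR$. The map
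$$n_C=u-y_C-u_C$$
is integer-valued and $(2A_{i-1}+2L)$-regular on $W_{i-1}\cap B\cap C^+$.

Therefore $y_C+[u_C]+[n_C]$ is an $O(1)$-regular lift of $\chi_i-\psi(z)$ on $B\cap C^+$, and it agrees with $u$ on $W_i'$. By $(*)$, these lifts and the restriction of $u$ to $W_i'$ combine into the required lift on $W_i\cap B$. Finally, take $\psi_R=\chi_q$. ∎

The second application combines local lifts into a global one.

**Lemma 7.6.** *Let $\chi:V(\Gamma)\to\mathbb T$ and $\zeta:V(\Gamma)\to\mathbb R^d$, and let $A$ be a positive integer. Suppose that, on every $C^+$, the map $\chi$ has a lift $\xi_C$ of slope at most $A$ that stays within $AR$ of $\zeta$. Then $\chi$ has a lift of slope $O(A)$.*

*Proof.* Suppose that we have a lift $\xi$ on $W_{i-1}$ of slope at most $A'$ that stays within $A'R$ of $\zeta$, where $A'\ge A$ is an integer. For a cluster $C$ of colour $i$, the map $\xi-\xi_C$ is integer-valued and $2A'$-regular on $W_{i-1}\cap C^+$.

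Keep $\xi$ on $W_i'$, and use $\xi_C+[\xi-\xi_C]$ on $C^+$, where Lemma 7.4 is applied with $X=W_i'$. By $(*)$, this gives a lift on $W_i$ with $A'$ replaced by $7A'$. After $q$ steps, the lift is defined everywhere. ∎

### 7.3 Proof of Theorem 7.2

Let $J=\lceil\log_2\log_2N\rceil$, and write
$$\psi=(\psi-\psi_1)+\sum_{j=0}^{J-1}\big(\psi_{2^j}-\psi_{2^{j+1}}\big)+\psi_{2^J}.$$
We lift each of these $J+2$ terms with slope $O(1)$, and add the lifts. Each $\psi_R$ is built directly from $\psi$, so the losses at different scales add rather than multiply.

By Lemma 7.5, the first term has norm $O(1)$ at every vertex. Representatives of least norm give a suitable lift.

For a middle term, work at scale $R=2^j$. Given a cluster $C$, choose $z\in C$. Both $\psi_R-\psi(z)$ and $\psi_{2R}-\psi(z)$ have $O(1)$-regular lifts on $C^+$, and hence so does their difference. Apply Lemma 7.6 with $\zeta=0$.

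For the last term, work at scale $R=2^J\ge\log_2N$. Choose independent uniform $\theta_1,\dots,\theta_d\in[0,1)$, and let $\zeta$ be the lift of $\psi$ with values in $\prod_i[\theta_i,\theta_i+1)$.

Fix vertices $v,v'$. Let $\varepsilon_i$ be the distance in $\mathbb R/\mathbb Z$ between the $i$-th coordinates of $\psi(v)$ and $\psi(v')$. Then $\sum_i\varepsilon_i\le\operatorname{dist}(v,v')$, and
$$\|\zeta(v)-\zeta(v')\|\le\sum_i\varepsilon_i+Z,$$
where $Z$ is a sum of independent indicators with means $\varepsilon_i$. The Chernoff bound gives $\Pr(Z\ge s)\le2^{-s}$ for $s\ge6\,\mathbb EZ$. By a union bound, some choice of the $\theta_i$ satisfies
$$\|\zeta(v)-\zeta(v')\|\le7\operatorname{dist}(v,v')+2\log_2N+1\qquad\text{for all }v,v'.$$

Given a cluster $C$ and $z\in C$, add $\zeta(z)$ to the lift of $\psi_R-\psi(z)$ from Lemma 7.5. This is a lift of $\psi_R$ on $C^+$. It has slope $O(1)$ and stays within $O(R)$ of $\zeta$. Lemma 7.6 completes the proof. ∎

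## 8 Further discussion

**Planar graphs.** The main open question is whether $\pi$ is bounded. By Theorem 1.2, any improvement of Theorem 7.1 carries over to every proper minor-closed class. Section 7 pays a constant for each scale between 1 and $\log n$. It never uses the fact that a demand has only two ends, and this may be where an improvement lies.

**Bounds.** We have not optimised the dependence on the adhesion or on $H$. The exponential factors in Theorem 1.5 come from Lemma 3.2 and from the induction in Section 4. A proof of Theorem 1.2 that avoids the structure theorem could give a much better constant.

**Algorithms.** Our theorems are existence statements. They show that the flow relaxation estimates the optimal congestion in $H$-minor-free graphs within a factor $O(\log\log n)$. We have not analysed the time needed to construct the paths.
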